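\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\sgn}{sgn}

\title{Stability and fluctuations of viscous shocks\\ for stochastic systems of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

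\begin{abstract}
The random motion of a shock is well understood for a single conservation law, where comparison principles and exact formulas are available. For systems these tools are missing, and the linearization at the shock has no spectral gap. We prove that every spectrally stable Lax shock of a system with identity viscosity, whatever its amplitude, survives spatially homogeneous conservative noise of size $\e$ up to time $\e^{-4+\eta}$, for any $\eta>0$. The exponent $4$ is that of the KPZ crossover. Throughout this range the position of the shock is an explicit drift plus an explicit Gaussian process, up to a smaller error. The proof combines Green function bounds with a pathwise integration by parts in time. As applications we obtain Brownian motion of the shock for equilibrium initial fluctuations, and fluctuations of order $\e t^{1/4}$ for deterministic initial data.
\end{abstract}

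\section{Introduction}

This paper is concerned with the stochastic system of viscous conservation laws
\begin{equation}\label{spde}
\begin{cases}
\mathrm du=[u_{xx}-f(u)_x]\dd t+\e\,\partial_x\rho*\big(\sigma(u)\dd W\big),& x\in\R,\ t>0,\ u(x,t)\in\R^n,\\
u(0)=\bar u+\e\,\rho*(\sigma^0\xi).
\end{cases}
\end{equation}
Here $\bar u$ is a standing shock profile, $W$ is a space-time white noise, $\xi$ is a spatial white noise and $\rho$ is a fixed mollifier. The hypotheses are listed in Section~\ref{s:prelim}. Equations of this kind are the basic model of nonlinear fluctuating hydrodynamics \cite{Spohn}, with $\e^2$ in the role of a temperature. The noise acts on the whole line and need not vanish at the end states, so random waves hit the shock at all times. Does the profile survive, and how does it move?

For one conservation law much is known. Shocks of the asymmetric exclusion process with product initial data move like Brownian motions \cite{GP,FF}. For deterministic data the fluctuations are smaller, as predicted in \cite{vB} and proved for the totally asymmetric process in \cite{FN}. For the Burgers equation, white noise initial perturbations were treated in \cite{WX}, and stochastic forcing in \cite{DR,DS}. Large deviations of scalar shocks are studied in \cite{GPY}. These works use order preservation, exact formulas or the scalar structure. For several conservation laws there are heuristics and simulations \cite{MS}, and exact solutions of particle systems with specially tuned rates \cite{RS}. The theory of stochastic travelling waves \cite{Funaki,HH,Mac} does allow systems, but it rests on a spectral gap, whereas the essential spectrum of a viscous shock reaches the origin. A gapless scalar problem with conservative noise, the Cahn--Hilliard front, is analysed in \cite{BBB}. To our knowledge, neither of the two questions above has been answered for \eqref{spde} with $n\ge2$.

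We answer both for weak noise, under the usual deterministic spectral condition. Let $T\le\e^{-4+\eta}$. We show that, with overwhelming probability, $u$ stays close to a translate $\bar u(\cdot-p(t))$ for all $t\le T$, on a spatial window of any polynomial size. Moreover
\begin{equation}\label{expansion}
p(t)=b\,\e^2t+\e Z(t)+O\big(\e^{-\kappa}(\e+\e^2\sqrt T)\big)\qquad\text{for every }\kappa>0.
\end{equation}
The constant $b$ and the Gaussian process $Z$ are explicit. The shock thus travels, and for random initial data also fluctuates, over distances far larger than its width. The part of $\e Z$ created by $W$ has size $\e T^{1/4}$, which dominates $\e^2\sqrt T$ precisely when $T\ll\e^{-4}$. This is the time at which the stochastic Burgers equation with noise $\e$ leaves its Gaussian regime.

The difficulty is that the perturbation is of size $\e$ everywhere and does not decay. The linearized flow acts on a bounded flux with norm $t^{-1/2}$. The deterministic iteration of \cite{ZH,Z11} therefore loses a factor $\e\sqrt T$ and stops at $T=\e^{-2}$. To go further we subtract the first two terms of the perturbation series, as is customary for singular SPDEs \cite{DPD,Hairer}. What remains is the product of the Gaussian first term with an unknown remainder. This product oscillates in time, but it is neither a martingale increment nor an explicit Gaussian polynomial. We estimate its convolution with the linearized flow path by path, using the integration by parts formula that underlies the pathwise mild solutions of \cite{PV,KN}. Only the time primitive of the flux then enters, and the loss drops from $\e\sqrt T$ to $\e T^{1/4}$. Two facts make this work. No characteristic speed equals the shock speed, so the noise decorrelates in time at each fixed point. Also, the conservative structure gives the decaying part of the linearized flow one more power $t^{-1/2}$ for its first time derivative.

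The limits of the result are as follows. The viscosity matrix is the identity, the noise is smooth in space, and we prove nothing at or beyond the time $\e^{-4}$. The main theorem is proved in Section~\ref{s:main}. Section~\ref{s:limits} derives the scaling limits, and Section~\ref{s:examples} computes the constants in two cases.

\section{Preliminaries}\label{s:prelim}

We write $g_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$, and $\Phi$ for the standard normal distribution function. The constants $c,C$ and those hidden in $\lesssim$ do not depend on $\e$ or $T$. Put $A(x)=f'(\bar u(x))$ and $\cL v=v_{xx}-(Av)_x$. Our assumptions are the following.

\begin{itemize}
\item[(A1)] The maps $f:\R^n\to\R^n$ and $\sigma:\R^n\to\R^{n\times n}$ are smooth, and $f'$ and $\sigma$ are bounded together with all their derivatives. The function $\rho\in C_c^\infty(\R)$ is even and nonnegative, with integral one. We have $\sigma^0(x)=\sigma^0_\pm\in\R^{n\times n}$ for $\pm x>0$. The white noises $W$ and $\xi$ are independent and $\R^n$-valued.
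\item[(A2)] The profile is a nonconstant solution of $\bar u'=f(\bar u)-f(u_-)$ with limits $u_\pm$ at $\pm\infty$. The eigenvalues of $A_\pm=f'(u_\pm)$ are real, simple and nonzero. The positive eigenvalues of $A_-$ and the negative eigenvalues of $A_+$ are called \emph{incoming}, and the others \emph{outgoing}. There are exactly $n+1$ incoming eigenvalues.
\item[(A3)] The operator $\cL$ has no nonzero $L^2$-eigenvalue with nonnegative real part. The profile is a transversal connection. The $n-1$ outgoing eigenvectors and $u_+-u_-$ form a basis of $\R^n$.
\end{itemize}

Condition (A2) describes a Lax shock, and (A3) is the Evans function condition of \cite{ZH}. The profile converges exponentially fast, with its derivatives. A shock of speed $s$ is reduced to this setting by replacing $f(u)$ with $f(u)-su$. By Picard iteration \cite{Walsh}, \eqref{spde} has a unique continuous mild solution with moments bounded on $\R\times[0,T]$, and its law does not depend on the probability space.

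Let $a_1,\dots,a_{n+1}$ be the incoming eigenvalues, which are distinct, and let $P_k$ be the corresponding eigenprojections of $A_-$ or $A_+$. By (A3) there is a unique row vector $\ell$ that annihilates the outgoing eigenvectors and satisfies $\ell(u_+-u_-)=1$. Set
\[
\ell_k=\ell P_k,\qquad\text{so that}\qquad\sum_{a_k>0}\ell_k=\sum_{a_k<0}\ell_k=\ell .
\]

Let $G(x,t;y)$ be the kernel of $e^{t\cL}$. We use the following weakened form of the bounds of Zumbrun and Howard \cite{ZH}; see also \cite{HZ,Z09}.

\begin{theorem}\label{t:green}
Under \emph{(A1)--(A3)} there are constant row vectors $l_k$ such that, for $t\ge1$ and $y\ne0$, we have $G=\bar u'(x)e^*(y,t)+G^*$, where
\[
e^*(y,t)=\sum_{k:\,a_ky<0}l_k\Big[\Phi\Big(\frac{|a_k|t-|y|}{\sqrt{2t}}\Big)-\Phi\Big(\frac{-|a_k|t-|y|}{\sqrt{2t}}\Big)\Big]
\]
and, for $j=0,1$,
\[
|\partial_y^jG^*|\lesssim e^{-c(|x-y|+t)}+t^{-\frac{1+j}2}\sum_{a,a'}\Big(e^{-c(x-y-at)^2/t}+e^{-c(x-a'(t-|y/a|))^2/t}\Big).
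\]
Here $a$ and $a'$ range over the eigenvalues of $A_\pm$.
\end{theorem}

We replace $e^*$ by a smooth function. Fix a smooth $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$, and define
\[
e(y,t)=\theta(t)\Big[\sum_k\ell_k\Phi\Big(\sgn(a_k)\frac{y+a_kt}{\sqrt{2t}}\Big)-\ell\Big].
\]
Then
\begin{equation}\label{ey}
\begin{gathered}
e_y(y,t)=\theta(t)\sum_k\sgn(a_k)\,\ell_k\,g_t(y+a_kt),\\
\|e_y(t)\|_{L^1}\lesssim1,\qquad\|e_y(t)\|_{L^\infty}+\|e_{ty}(t)\|_{L^1}\lesssim t^{-1/2}.
\end{gathered}
\end{equation}
We also introduce the $(n+1)\times n$ kernel $K$ and the operators $\cK(t)$ on $L^\infty(\R)$ given by
\[
K(x,t;y)=\begin{pmatrix}G(x,t;y)-\bar u'(x)e(y,t)\\-e_t(y,t)\end{pmatrix},\qquad
\cK(t)\varphi(x)=\int K_y(x,t;y)\varphi(y)\dd y .
\]
The next lemma is proved in Appendix~\ref{s:app}.

\begin{lemma}\label{l:kernel}
There are finitely many $\alpha_i\in\R$ and $\beta_i\in\R\setminus\{0\}$ such that, for all $t>0$,
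\begin{equation}\label{env}
|K|+t^{1/2}|K_y|\lesssim\Gamma(x,t;y):=t^{-1/2}\sum_ie^{-c|y-\alpha_ix-\beta_it|/\sqrt t}.
\end{equation}
For the first $n$ rows only terms with $\alpha_i\ne0$ are needed. Furthermore,
\begin{equation}\label{op}
\|\cK(t)\|\lesssim t^{-1/2}\quad(t>0),\qquad\|\cK'(t)\|\lesssim t^{-1}\quad(t\ge1).
\end{equation}
\end{lemma}

Uniformly in the remaining variables,
\begin{equation}\label{gamma}
\Gamma\lesssim t^{-1/2},\qquad\int\Gamma\dd y\lesssim1,\qquad\int_0^\infty\Gamma\dd t\lesssim1 .
\end{equation}
For the last bound substitute $t=s^2$ and use $\beta_i\ne0$. The terms with $\alpha_i\ne0$ also have bounded integrals in $x$. The smoothed kernels $K^0=K*\rho$ and $K^1=K_y*\rho=K*\rho'$, with convolution in $y$, satisfy
\begin{equation}\label{smooth}
|K^0(x,t;z)|+(1+t)^{1/2}|K^1(x,t;z)|\lesssim\Gamma(x,1+t;z),\qquad\|K^1(x,t;\cdot)\|_{L^2}^2\lesssim(1+t)^{-3/2}.
\end{equation}

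We fix $\eta\in(0,1)$ and $\nu\ge5$, and always assume
\[
2\le T\le\e^{-4+\eta},\qquad\Lambda=\e^{-\nu}.
\]
For a random quantity $\zeta$ and a deterministic $\lambda>0$, the notation $\zeta\prec\lambda$ has the following meaning. For all $\kappa,N>0$ and all small $\e$, uniformly in $T$, we have $|\zeta|\le\e^{-\kappa}\lambda$ on an event of probability at least $1-\e^N$. In particular $\log T\prec1$. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$.

\begin{lemma}\label{l:sup}
Let $\zeta$ be a continuous random field on a convex subset of $\R^d$ of diameter at most $\e^{-C}$, and let $\lambda\ge\e^C$. Suppose that for every $q<\infty$
\[
\|\zeta(z)\|_q\le C_q\lambda,\qquad\|\zeta(z)-\zeta(z')\|_q\le C_q\e^{-C}|z-z'|^{1/4}\quad(|z-z'|\le1).
\]
Then $\sup|\zeta|\prec\lambda$.
\end{lemma}

\begin{proof}
Cover the set by polynomially many cubes of side $\e^{8C}$. By Kolmogorov's continuity theorem, the supremum over one cube has $L^q$-norm at most $C_q'\lambda$ for large $q$. Now use Markov's inequality and a union bound.
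\end{proof}

We apply this lemma to convolutions of the above kernels with integrands whose moments are polynomially bounded, and to products and time integrals of such convolutions. For these fields the crude increment bound follows from ordinary parabolic smoothing, so we shall only check the first condition.

\section{Viscous shocks under conservative noise}\label{s:main}

\begin{definition}[Shock position]
The position $p(t)$ is the smallest minimizer, over $|p|\le\Lambda$, of $\sup_{|x|\le\Lambda}|u(x,t)-\bar u(x-p)|$.
\end{definition}

Let $a_j^\pm$ and $P_j^\pm$ denote all the eigenvalues and eigenprojections of $A_\pm$. Put $k_\pm(z,t)=\sum_jP_j^\pm(g_t*\rho')(z-a_j^\pm t)$ and
\[
\Sigma_\pm=\int_0^\infty\!\!\int k_\pm\,\sigma(u_\pm)\sigma(u_\pm)^\top k_\pm^\top\dd z\dd t .
\]
This is the stationary one-point covariance of the equation linearized at $u_\pm$. The drift is the resulting correction to the Rankine--Hugoniot speed:
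\begin{equation}\label{drift}
m_\pm=-\tfrac12\sum_{i,j}\partial_i\partial_jf(u_\pm)\,\Sigma_\pm^{ij},\qquad b=\ell\,(m_--m_+).
\end{equation}
Given a space-time white noise $\tW$ independent of $\xi$, define the Gaussian process
\begin{equation}\label{Z}
Z(t)=-\int(e*\rho)(z,t)\,\sigma^0(z)\,\xi(\mathrm dz)+\int_0^t\!\!\int(e_y*\rho)(z,t-s)\,\sigma(\bar u(z))\,\tW(\mathrm dz,\mathrm ds).
\end{equation}
Its law does not depend on $\e$. Our main result is the following.

\begin{theorem}\label{t:main}
Assume \emph{(A1)--(A3)} and let $2\le T\le\e^{-4+\eta}$. The solution of \eqref{spde} and the process \eqref{Z} can be realized on one probability space in such a way that
\begin{gather}
\sup_{t\le T}\ \sup_{|x|\le\Lambda}|u(x,t)-\bar u(x-p(t))|\prec\e,\label{main1}\\
\sup_{t\le T}|p(t)-b\e^2t-\e Z(t)|\prec\e+\e^2\sqrt T.\label{main2}
\end{gather}
\end{theorem}

\begin{remark}
Estimate \eqref{main1} concerns only the law of $u$, so it holds in every realization. Some spatial window is necessary, because nondegenerate noise produces large fluctuations somewhere on the line.
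\end{remark}

We start the proof with $\xi$ and $\tW$, and solve a truncated equation in the frame of the shock. The noise $W$ is constructed at the end. The phase is tracked as in \cite{ZH,Z11}. We use the abbreviations
\begin{gather*}
\cK*F(t)=\int_0^t\cK(t-s)F(s)\dd s,\qquad\cE*F(t)=\int_0^t\!\!\int e_y(y,t-s)F(y,s)\dd y\dd s,\\
K^1\star H(x,t)=\int_0^t\!\!\int K^1(x,t-s;z)H(z,s)\,\tW(\mathrm dz,\mathrm ds).
\end{gather*}
For $U=(v,w)\in\R^n\times\R$ let
\begin{equation}\label{N}
\cN(U)=wv-f(\bar u+v)+f(\bar u)+Av=Q(U,U)+Q_3(U)+O(|U|^4).
\end{equation}
Here $Q$ is the symmetric bilinear map with $Q(U,U)=wv-\frac12f''(\bar u)(v,v)$, and $Q_3(U)=-\frac16f'''(\bar u)(v,v,v)$. Their coefficients are bounded functions of $x$ alone.

Let $\chi$ be a smooth cut-off that equals one on $[-4\Lambda,4\Lambda]$, is supported in $I=[-5\Lambda,5\Lambda]$, and satisfies $0\le\chi\le1$ and $|\chi'|\lesssim1/\Lambda$. Let $\pi$ be the projection of $\R^{n+1}$ onto its closed unit ball. Define the Gaussian field
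\[
X(x,t)=\e\int K^0(x,t;z)\sigma^0(z)\,\xi(\mathrm dz)-\e K^1\star\sigma(\bar u)(x,t),
\]
and denote its first $n$ components by $X^v$. The equation
\begin{equation}\label{U}
U=X-\cK*\big(\chi\cN(\pi U)\big)-\e K^1\star\big(\chi[\sigma(\bar u+v)-\sigma(\bar u)]\big)
\end{equation}
has bounded Lipschitz nonlinearities. Picard iteration gives a unique continuous adapted solution $U=(v,w)$ on $\R\times[0,T]$, with $\|U(x,t)\|_q\lesssim\sqrt T$. The component $w$ does not depend on $x$, and we set $\delta(t)=\int_0^tw\dd s$. Since $e$ vanishes for $t\le1$, Fubini's theorem gives
\begin{equation}\label{delta}
\delta(t)=\e Z(t)+\cE*\big(\chi\cN(\pi U)\big)(t)+\e\int_0^t\!\!\int(e_y*\rho)(z,t-s)\,\chi[\sigma(\bar u+v)-\sigma(\bar u)]\,\tW(\mathrm dz,\mathrm ds).
\end{equation}
The second-order part of $U$ is
\[
Y=-\cK*\big(\chi Q(X,X)\big)-\e K^1\star\big(\chi\sigma'(\bar u)X^v\big).
\]

We first prove the deterministic estimates. For continuous functions on $I\times[0,t_*]$, where $t_*\le T$, write $|\cdot|_I$ for the supremum over $x\in I$ and set
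\begin{align*}
\|F\|_-&=\sup_t|F(t)|_I+\sup_{1\le t_2-t_1\le\sqrt T}(t_2-t_1)^{-1/2}\Big|\int_{t_1}^{t_2}F\dd t\Big|_I,\\
\|R\|_+&=T^{-1/4}\sup_t|R(t)|_I+\sup_{s,t}\frac{|R(t)-R(s)|_I}{(1+|t-s|)^{1/2}} .
\end{align*}
Note that $\|F\|_-\le2T^{1/4}\sup|F|$ and $\|R\|_+\le3\sup|R|$.

\begin{lemma}\label{l:path}
Uniformly in $t_*\le T$,
\begin{align}
\|\cK*(\chi F)\|_+&\lesssim\log T\,\|F\|_-,\label{p1}\\
\sup_t|\cE*(\chi F)(t)|&\lesssim T^{3/4}\|F\|_-,\label{p2}\\
\|FR\|_-&\lesssim T^{1/4}\log T\,\|F\|_-\|R\|_+.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Normalize $\|F\|_-=\|R\|_+=1$, and extend all functions by zero to negative times. Let $H$ be bounded and $M(t)=\int_0^tH\dd s$. For $t\ge1$, integration by parts as in \cite{PV,KN} gives
\[
\cK*H(t)=\int_{t-1}^t\cK(t-s)H(s)\dd s+\cK(t)M(t-1)-\int_0^{t-1}\cK'(t-s)\big[M(t-1)-M(s)\big]\dd s .
\]
By \eqref{op} we conclude, for all $t\le t_*$, that
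\begin{equation}\label{ibp}
|\cK*H|\lesssim\sup|H|+\log T\,\sup|M|.
\end{equation}
Take $H_h=\chi(F-F(\cdot-h))$ with $0<h\le\sqrt T$. Its primitive is $\chi\int_{t-h}^tF\dd s=O((1+h)^{1/2})$. Therefore
\begin{equation}\label{incr}
|\cK*(\chi F)(t)-\cK*(\chi F)(t-h)|=|\cK*H_h(t)|\lesssim(1+h)^{1/2}\log T .
\end{equation}
Averaging over $h$ yields
\begin{equation}\label{split}
\chi F=\frac1{\sqrt T}\int_0^{\sqrt T}H_h\dd h+\chi\bar F,\qquad\bar F(t)=\frac1{\sqrt T}\int_{t-\sqrt T}^tF\dd s=O(T^{-1/4}).
\end{equation}
As $|\cK*(\chi\bar F)|\lesssim\sqrt T\,T^{-1/4}$, we obtain $|\cK*(\chi F)|\lesssim T^{1/4}\log T$. This also controls increments over times longer than $\sqrt T$, and \eqref{p1} follows.

Similarly, $\cE*H(t)=\int_0^t\int e_{ty}(y,t-s)M(y,s)\dd y\dd s$. By \eqref{ey}, $|\cE*H_h|\lesssim\sqrt T\,T^{1/4}$ and $|\cE*(\chi\bar F)|\lesssim T\,T^{-1/4}$. With \eqref{split} this proves \eqref{p2}.

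For \eqref{p3} we use Young's argument \cite{Young} at the critical exponent. Clearly $|FR|\le T^{1/4}$. Take an interval of length $h\in[1,\sqrt T]$, and bisect it repeatedly until the pieces have length in $[1,2)$. Let $s_j$ be the sum, over the $2^j$ pieces $[t_1,t_2]$ of generation $j$, of $R(t_1)\int_{t_1}^{t_2}F\dd t$. Then
\[
|s_0|\le T^{1/4}h^{1/2},\qquad|s_{j+1}-s_j|\lesssim2^j(2^{-j}h)^{1/2}(2^{-j}h)^{1/2}=h .
\]
The last sum differs from the integral of $FR$ by $O(h)$. There are $O(\log T)$ generations, and $h\le T^{1/4}h^{1/2}$.
\end{proof}

We turn to the Gaussian field. Put $\cC(x,t;x',t')=\e^{-2}|\E[X(x,t)\otimes X(x',t')]|$, and define $\cC^v$ in the same way with $X^v$ in place of $X$.

\begin{lemma}\label{l:cov}
For all $x,x'\in\R$ and $t,t'\le T$,
\begin{equation}\label{cov}
\cC\lesssim(1+|t-t'|)^{-1/2},\qquad\int_t^T\cC\dd t'\lesssim\log T,\qquad\int_\R\cC^v\dd x'\lesssim\log T .
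\end{equation}
Consequently, for deterministic $\varphi$ with $|\varphi|\le1$ and $0\le t_1<t_2\le T$,
\begin{equation}\label{white}
\Big\|\int_{t_1}^{t_2}\varphi(t)X(x,t)\dd t\Big\|_2\lesssim\e\big((t_2-t_1)\log T\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{smooth},
\[
\cC\lesssim\int\Gamma(x,1+t;z)\Gamma(x',1+t';z)\dd z+\int_0^{t\wedge t'}\!\!\int\frac{\Gamma(x,1+t-s;z)\,\Gamma(x',1+t'-s;z)}{(1+t-s)^{1/2}(1+t'-s)^{1/2}}\dd z\dd s .
\]
We use \eqref{gamma}. For the first bound let $t\le t'$, estimate the second factor $\Gamma$ by its supremum, and integrate the first in $z$. This gives
\[
\cC\lesssim(1+t')^{-1/2}+\int_0^t(1+t-s)^{-1/2}(1+t'-s)^{-1}\dd s\lesssim(1+t'-t)^{-1/2}.
\]
For the second bound use $1+t'-s\ge1+t-s$, and integrate first in $t'$ and then in $z$. What is left is $1+\int_0^t(1+t-s)^{-1}\dd s$. For the third, integrate first in $x'$, which is possible because only terms with $\alpha_i\ne0$ occur, and then in $z$. Finally, \eqref{white} follows from the second bound by symmetry in $t$ and $t'$.
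\end{proof}

\begin{lemma}\label{l:mean}
Let $m(y)=m_\pm$ for $\pm y>0$. Then
\[
\big|\E Q(X,X)(y,s)-\e^2m(y)\big|\lesssim\e^2\big[(1+|y|)^{-1/2}+(1+s)^{-1/2}\big].
\]
\end{lemma}

\begin{proof}
The left side is $O(\e^2)$, so we may assume that $|y|$ is large, say $y>0$. By \eqref{smooth},
\[
\e^{-2}\E[X\otimes X](y,s)=\int_0^s\!\!\int K^1(y,\tau;z)\,\sigma\sigma^\top(\bar u(z))\,K^1(y,\tau;z)^\top\dd z\dd\tau+O\big((1+s)^{-1/2}\big).
\]
Let $\tau_0=\min(s,c_0y)$ with a small constant $c_0$. Times $\tau\ge\tau_0$ contribute $O((1+\tau_0)^{-1/2})$ to this integral, and also to the integral defining $\Sigma_+$.

For $\tau\le c_0y$ we compare $G$ with the kernel $G_+$ of $\partial_x^2-A_+\partial_x$. We have the standard bound $|G(x,\tau;z)|\lesssim e^{C\tau}\tau^{-1/2}e^{-c|x-z|^2/\tau}$ and the Duhamel formula
\[
(G-G_+)(y,\tau;z)=-\int_0^\tau\!\!\int\partial_yG_+(y,\tau-r;x)\,(A(x)-A_+)\,G(x,r;z)\dd x\dd r .
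\]
For $x\ge y/2$ the middle factor is $O(e^{-cy})$. For $x\le y/2$ the first factor has a Gaussian tail. If $c_0$ is small, the difference is therefore $O(e^{-cy})$ in $L^1(\mathrm dz)$. Also $\bar u'(y)=O(e^{-cy})$.

It follows that the first $n$ rows of $K^1(y,\tau;\cdot)$ equal $-k_+(y-\cdot,\tau)$ up to $O(e^{-cy})$ in $L^2$. In particular, they are $O(e^{-cy})$ in $L^2(-\infty,y/2)$. On $(y/2,\infty)$ the last row of $K^1$ is $O(e^{-cy})$ in $L^2$, and $\sigma(\bar u)=\sigma(u_+)+O(e^{-cy})$. Thus, up to the stated error, $\e^{-2}\E[X^v\otimes X^v]$ equals $\Sigma_+$, and the covariance of $X^v$ with the last component of $X$ vanishes. Since $f''(\bar u(y))=f''(u_+)+O(e^{-cy})$, the claim follows.
\end{proof}

The next lemma contains all the estimates of explicit stochastic terms.

\begin{lemma}\label{l:chaos}
On $I\times[0,T]$ we have
\begin{gather}
\|X\|_-\prec\e,\qquad\sup|Y|\prec\e^2,\qquad\|Q(X,Y)\|_-+\|Q_3(X)\|_-\prec\e^3,\label{c1}\\
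\sup_{t\le T}\big|\cE*(\chi Q(X,X))(t)-b\e^2t\big|\prec\e^2\sqrt T.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
All quantities inside the suprema lie in the Wiener chaoses of order at most three of $(\xi,\tW)$. By hypercontractivity and Lemma~\ref{l:sup}, it suffices to bound second moments, and powers of $\log T$ are harmless. We use Wick's formula and the fact that symmetrizing a kernel does not increase its $L^2$-norm \cite{Janson}. The bound on $X$ follows from Lemma~\ref{l:cov}.

\emph{Step 1: means.} Integration by parts in $y$ gives
\[
\int K_y(x,\tau;y)\chi m\dd y=-K(x,\tau;0)(m_+-m_-)-\int K\chi'm\dd y .
\]
By \eqref{gamma}, its absolute value has integral $O(1+T/\Lambda)=O(1)$ over $\tau\le T$. Moreover,
\[
\int\Gamma(x,\tau;y)(1+|y|)^{-1/2}\dd y\lesssim\sum_i(1+|\alpha_ix+\beta_i\tau|)^{-1/2}.
\]
Lemma~\ref{l:mean} and $\beta_i\ne0$ now give
\[
\e^{-2}|\E Y(x,t)|\lesssim1+\int_0^t\tau^{-1/2}\Big[\sum_i(1+|\alpha_ix+\beta_i\tau|)^{-1/2}+(1+t-\tau)^{-1/2}\Big]\mathrm d\tau\lesssim\log T .
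\]
The $k$-th Gaussian in \eqref{ey} is centred at $-a_k\tau$. Hence $\int e_y(y,\tau)\chi m\dd y=b+O(e^{-c\tau})$ for $\tau\le T$, and $\int|e_y|(1+|y|)^{-1/2}\dd y\lesssim(1+\tau)^{-1/2}$. By Lemma~\ref{l:mean},
\[
\E\big[\cE*(\chi Q(X,X))(t)\big]=b\e^2t+O(\e^2\sqrt T).
\]

\emph{Step 2: second chaos.} Every monomial of $Q(X,X)$ contains a component of $X^v$. For a deterministic kernel $H$, the variance of $\int_0^t\int H(y,t-s)\chi Q(X,X)\dd y\dd s$ is therefore bounded by $C\e^4$ times the integral of $|H|\otimes|H|$ against $\cC\,\cC^v$. By the first and third bounds in \eqref{cov}, this is at most
\[
C\e^4\log T\int_0^T\!\!\int_0^{\tau'}\|H(\tau)\|_{L^1}\|H(\tau')\|_{L^\infty}(1+\tau'-\tau)^{-1/2}\dd\tau\dd\tau'.
\]
For $H=e_y$ the double integral is $O(T)$, which proves \eqref{c2}. For $H=K_y(x,\cdot\,;\cdot)$ the two norms are $O(\tau^{-1/2})$ and $O(1/\tau')$, and the double integral is $O(\log T)$. The stochastic integral in $Y$ has variance $O(\e^4)$, by It\^o's isometry and \eqref{smooth}. Thus $\|Y(x,t)\|_2\lesssim\e^2\log T$, and $\sup|Y|\prec\e^2$.

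\emph{Step 3: cubic terms.} The supremum parts of the last two norms in \eqref{c1} follow from what we have proved. It remains to show that the integrals over $[t_1,t_2]$, at fixed $x$, have $L^2(\Omega)$-norm at most
\begin{equation}\label{target}
C\e^3(t_2-t_1)^{1/2}(\log T)^2 .
\end{equation}
The field $Q_3(X)$ is centred. Each Wick pairing in its covariance links the two points at least once, so this covariance is $O(\e^6\cC)$. The second bound in \eqref{cov} gives \eqref{target}.

Next consider a product $X^i(x,t)Y^j(x,t)$. The term $X^i\,\E Y^j$ is covered by \eqref{white} and Step~1. The rest has a component in the third chaos and one in the first. The time integral of the third-chaos component has variance at most
\[
C\int_{t_1}^{t_2}\!\!\int_{t_1}^{t_2}\e^2\cC(x,t;x,t')\,|\mathrm{Cov}(Y^j(x,t),Y^j(x,t'))|\dd t\dd t'\lesssim\e^6(t_2-t_1)(\log T)^3 .
\]
The first-chaos component arises by pairing $X^i(x,t)$ with one of the two Gaussian factors in $Y^j$. There are three possibilities.
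\begin{itemize}
\item Pairing with a factor of $Q(X,X)$ gives $\int_0^t\int\varphi(t,\tau,y)X(y,t-\tau)\dd y\dd\tau$, with deterministic $\varphi$. By \eqref{cov}, $|\varphi|\lesssim\e^2|K_y(x,\tau;y)|(1+\tau)^{-1/2}$. This bound does not depend on $t$, and its integral in $(\tau,y)$ is $O(\e^2\log T)$. Apply \eqref{white} for each fixed $(\tau,y)$, and then Minkowski's inequality.
\item Pairing with $\tW$ in the stochastic integral gives a term of the same form, with $|\varphi|\lesssim\e^2|K^1(x,\tau;y)|^2$. This is integrable by \eqref{smooth}.
\item Pairing with $X^v$ in the stochastic integral gives a Wiener integral whose kernel is $O(\e^3|K^1(x,t-s;z)|)$. The proof of \eqref{white} used only the absolute value of the kernel, so it applies to this term with an extra factor $\e^2$.
\end{itemize}
In each case we obtain \eqref{target}.
\end{proof}

We can now control the full solution of \eqref{U}. Put $V=U-X$. For $\kappa\in(0,\eta/20)$ define the stopping time
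\[
\tau_*=T\wedge\inf\big\{t\ge0:\ |X(t)|_I\ge\e^{1-\kappa}\ \text{ or }\ |V(t)|_I\ge\e^{2-2\kappa}\big\}.
\]

\begin{lemma}\label{l:boot}
For every $N$ and all small $\e$ we have $\mathbb P(\tau_*=T)\ge1-\e^N$. Moreover, on $I\times[0,T]$,
\[
\sup|U|\prec\e,\qquad\|\cN(U)-Q(X,X)\|_-\prec\e^3 .
\]
\end{lemma}

\begin{proof}
Before $\tau_*$ we have $|U|\le2\e^{1-\kappa}$ on $I$, so $\pi U=U$ there. In addition,
\[
H:=\chi\big[\sigma(\bar u+v)-\sigma(\bar u)-\sigma'(\bar u)X^v\big]=O(\e^{2-2\kappa}).
\]
Let $\cM=-\e K^1\star(H\mathbf 1_{[0,\tau_*)})$. The Burkholder--Davis--Gundy inequality, \eqref{smooth} and Lemma~\ref{l:sup} give $\sup|\cM|\prec\e^{3-2\kappa}$. By locality of the It\^o integral, the remainder $R=V-Y$ satisfies, on $[0,\tau_*]$,
\[
R=\cM-\cK*(\chi F),\qquad F:=\cN(U)-Q(X,X).
\]
By \eqref{N}, on $I\times[0,\tau_*)$,
\[
F=2Q(X,Y)+Q_3(X)+2Q(X,R)+O(\e^{4-4\kappa}).
\]
With probability at least $1-\e^N$ we have
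\[
\|X\|_-<\e^{1-\kappa},\quad\sup|Y|\le\e^{2-\kappa},\quad\|Q(X,Y)\|_-+\|Q_3(X)\|_-\le\e^{3-\kappa},\quad\sup|\cM|\le\e^{3-3\kappa}.
\]
We work on this event and take all norms on $[0,\tau_*]$. Put $\mu=\e T^{1/4}$, so that $\mu\le\e^{\eta/4}\le\e^{5\kappa}$. By \eqref{p3} and \eqref{p1},
\begin{align*}
\|F\|_-&\lesssim\e^{3-\kappa}+\mu\e^{3-4\kappa}+\mu\e^{-\kappa}\log T\,\|R\|_+,\\
\|R\|_+&\lesssim\e^{3-3\kappa}+\log T\,\|F\|_- .
\end{align*}
The norm $\|R\|_+$ is finite by continuity, and $\mu\e^{-\kappa}(\log T)^2\to0$. Absorbing the last term, we find $\|R\|_+\lesssim\e^{3-3\kappa}$ and $\|F\|_-\lesssim\e^{3-\kappa}$. Hence, on $[0,\tau_*]$,
\[
|V|_I\le\e^{2-\kappa}+CT^{1/4}\e^{3-3\kappa}\le\e^{2-\kappa}+C\e^{2+2\kappa}<\e^{2-2\kappa}.
\]
Neither threshold in the definition of $\tau_*$ is reached, so $\tau_*=T$. Since $\kappa$ can be taken arbitrarily small, the lemma follows.
\end{proof}

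It remains to return to the original frame and remove the truncation. Define $W$ by
\[
\int_0^t\!\!\int\varphi(z)\,W(\mathrm dz,\mathrm ds)=\int_0^t\!\!\int\varphi(z+\delta(s))\,\tW(\mathrm dz,\mathrm ds),\qquad\varphi\in L^2(\R).
\]
Translations preserve the $L^2$ inner product, and $\delta$ is adapted. By L\'evy's characterization, $W$ is a space-time white noise for the filtration generated by $\xi$ and $\tW$. In particular it is independent of $\xi$. Let $u$ be the solution of \eqref{spde} driven by $(\xi,W)$, and let
\[
\hat u(x,t)=(\bar u+v)(x-\delta(t),t).
\]

\begin{lemma}\label{l:compare}
We have $\sup_{t\le T}\sup_{|x|\le\Lambda}|u-\hat u|\prec\e^2$.
\end{lemma}

\begin{proof}
Insert the definition of $K$ into the first $n$ rows of \eqref{U}. By \eqref{delta}, the terms containing $e$ add up to $\delta(t)\bar u'$. Since $e^{t\cL}\bar u'=\bar u'$, the function $v$ is a mild solution of
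\[
\mathrm dv=\big[\cL v+\dot\delta\bar u'+\partial_x(\chi\cN(\pi U))\big]\mathrm dt+\e\,\partial_x\rho*\big([\sigma(\bar u)+\chi(\sigma(\bar u+v)-\sigma(\bar u))]\dd\tW\big),
\]
with $v(0)=\e\rho*(\sigma^0\xi)$. The shift $\delta$ is $C^1$ and $\dot\delta=w$. Testing with $\varphi(\cdot+\delta(t))$ and using \eqref{N}, we obtain
\[
\mathrm d\hat u=[\hat u_{xx}-f(\hat u)_x+\partial_xh_1]\dd t+\e\,\partial_x\rho*\big([\sigma(\hat u)+h_2]\dd W\big),\qquad\hat u(0)=u(0).
\]
Here $h_1$ and $h_2$ are the translates by $\delta(t)$ of $\chi\cN(\pi U)-\cN(U)$ and of $(1-\chi)(\sigma(\bar u)-\sigma(\bar u+v))$. Before $\tau_*$ we have $|\delta|\le T\le\Lambda$, so both vanish for $|x|\le3\Lambda$. For all $x$, the variables $h_i(x,t)\mathbf 1_{t<\tau_*}$ have $L^q(\Omega)$-norm at most $C_qT^C$, because the same is true of the suprema of $v$ over intervals of length $2T$.

Write $u-\hat u$ in mild form with the heat kernel. Let $\Delta$ be the same expression with all integrands multiplied by $\mathbf 1_{[0,\tau_*)}$. Then $\Delta=u-\hat u$ on $[0,\tau_*]$. The number
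\[
n_q=\sup_{x\in\R,\ t\le T}e^{-\lambda t-|x|}\|\Delta(x,t)\|_q
\]
is finite. We have $\int|g_\tau'|e^{|z|}\dd z\lesssim\tau^{-1/2}e^{2\tau}$ and $\int|g_\tau*\rho'|^2e^{2|z|}\dd z\lesssim e^{2\tau}$, and $f$ and $\sigma$ are Lipschitz. For $\lambda\ge4$, the Minkowski and Burkholder--Davis--Gundy inequalities therefore give
\[
n_q\le C_q\lambda^{-1/2}\big(n_q+T^Ce^{-3\Lambda}\big).
\]
Fix $\lambda$ large, depending only on $q$. For $|x|\le\Lambda$ we get $\|\Delta(x,t)\|_q\lesssim T^Ce^{\lambda T-2\Lambda}\lesssim\e^2$, because $T\le\e\Lambda$. The same weighted bounds on the integrands control the increments of $\Delta$. Lemmas~\ref{l:sup} and~\ref{l:boot} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemmas~\ref{l:boot} and~\ref{l:compare},
\[
\sup_{t\le T}\sup_{|x|\le\Lambda}|u(x,t)-\bar u(x-\delta(t))|\prec\e .
\]
On $\{\tau_*=T\}$ we have $|\delta|\le\Lambda$, so the definition of $p$ gives \eqref{main1}. Evaluating both estimates at $x=\delta(t)$ shows that $\sup_t|\bar u(\delta-p)-\bar u(0)|\prec\e$. The profile is a nonconstant heteroclinic orbit of an autonomous equation, and hence $|\bar u(z)-\bar u(0)|\ge c\min(|z|,1)$. Thus $\sup_t|p-\delta|\prec\e$.

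Now use \eqref{delta} on $\{\tau_*=T\}$. By \eqref{c2}, \eqref{p2} and Lemma~\ref{l:boot},
\[
\sup_{t\le T}\big|\cE*(\chi\cN(U))(t)-b\e^2t\big|\prec\e^2\sqrt T+\e^3T^{3/4}\le2\e^2\sqrt T .
\]
In the last term of \eqref{delta}, the factor $\chi[\sigma(\bar u+v)-\sigma(\bar u)]$ is $O(\e^{1-\kappa})$ before $\tau_*$, and $\int_0^T\|e_y\|_{L^2}^2\dd t\lesssim\sqrt T$. Stopping at $\tau_*$ as before, we see that this term is $\prec\e^{2-\kappa}T^{1/4}$, uniformly in $t$. Since $\kappa$ is arbitrarily small, \eqref{main2} follows.
\end{proof}

\section{Applications: Scaling limits of the shock position}\label{s:limits}

Let $S_\pm=\sigma^0_\pm(\sigma^0_\pm)^\top$. For an incoming mode $k$, write $(u_k,S_k)=(u_-,S_-)$ if $a_k>0$, and $(u_k,S_k)=(u_+,S_+)$ if $a_k<0$. Put $\hat p(t)=p(t)-b\e^2t$.

\begin{theorem}\label{t:limits}
Assume \emph{(A1)--(A3)}, and let $T=T_\e$ satisfy $\e^{-\eta}\le T\le\e^{-4+\eta}$. As $\e\to0$, the following limits hold in the sense of finite-dimensional distributions.
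\begin{itemize}
\item[1)] The process $\hat p(Tr)/(\e\sqrt T)$, $r\ge0$, converges to the centred Gaussian process with covariance
\[
\sum_{j,k:\ a_ja_k>0}\ell_jS_k\ell_k^\top\,\min(|a_j|r,|a_k|r').
\]
If the matrices $A_\pm S_\pm$ are symmetric, the limit is a Brownian motion with variance $Dr$, where
\begin{equation}\label{D}
D=\sum_{k=1}^{n+1}|a_k|\,\ell_kS_k\ell_k^\top .
\end{equation}
\item[2)] If $\sigma^0=0$, the process $\hat p(T+\sqrt Tr)/(\e T^{1/4})$, $r\in\R$, converges to the stationary centred Gaussian process with covariance
\[
\sum_{k=1}^{n+1}|\ell_k\sigma(u_k)|^2\int_0^1g_{2s}\big(a_k(r-r')\big)\dd s .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{t:main} with $\eta/2$ in place of $\eta$, on a time interval whose length is a fixed multiple of $T$. For small $\kappa$ we have $\e^{-\kappa}(\e+\e^2\sqrt T)=o(\e T^{1/4})$. We may therefore replace $\hat p$ by $\e Z$, and only covariances need to be computed.

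1) The second term in \eqref{Z} has variance $O(\sqrt T)$ and does not contribute. The function $z\mapsto(e*\rho)(Tz,Tr)$ converges in $L^2$ to $\sum_k\ell_k\mathbf 1_{J_k}$, where $J_k$ is the interval between $0$ and $-a_kr$. This gives the covariance. Suppose that $A_\pm S_\pm$ is symmetric and that $j\ne k$ belong to the same side. Then $a_j\ell_jS_k\ell_k^\top=a_k\ell_jS_k\ell_k^\top$, so the cross terms vanish.

2) Let $t=T+\sqrt Tr$ and $t'=T+\sqrt Tr'$. Insert \eqref{ey} into It\^o's isometry. The contribution of a pair $(j,k)$ is bounded by a constant times
\[
\int_0^{t\wedge t'}(g_{t+t'-2s}*\rho*\rho)\big(a_j(t-s)-a_k(t'-s)\big)\dd s .
\]
For $j\ne k$ the argument equals $(a_j-a_k)(t-s)+O(\sqrt T)$. The integrand is then exponentially small for $t-s\ge C\sqrt T$, and the integral is $O(T^{1/4})$. For $j=k$, replacing $\theta$ by $1$ and $\sigma(\bar u)$ by $\sigma(u_k)$ costs $O(1)$. We are left with $|\ell_k\sigma(u_k)|^2$ times the displayed integral. After the substitution $t-s=Ts'$, this integral equals $\sqrt T\int_0^1g_{2s'}(a_k(r-r'))\dd s'+o(\sqrt T)$.
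\end{proof}

\begin{remark}\label{r:eq}
Suppose that the system has a strictly convex entropy $\mathcal H$. Thermal equilibrium on both sides corresponds to $S_\pm=\mathcal H''(u_\pm)^{-1}$ and $\sigma\sigma^\top(u_\pm)=2S_\pm$. Then $A_\pm S_\pm$ is symmetric, so \eqref{D} applies. Moreover $P_j^\pm S_\pm(P_k^\pm)^\top=0$ for $j\ne k$, which gives $\Sigma_\pm=\|\rho\|_{L^2}^2S_\pm$. In part 2), the limit is a sum of $n+1$ independent spatial profiles of additive stochastic heat equations, one for each incoming characteristic.
\end{remark}

\section{Examples}\label{examples}\label{s:examples}

\begin{example}[One conservation law]
For $n=1$ we have $\ell=(u_+-u_-)^{-1}$, and \eqref{D} becomes
\[
D=\frac{|f'(u_-)|S_-+|f'(u_+)|S_+}{(u_+-u_-)^2}.
\]
With the flux of the exclusion process in the frame of the shock, and with $S_\pm=u_\pm(1-u_\pm)$, this is the constant found in \cite{FF}.
\end{example}

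\begin{example}[Gas dynamics]
Let $u=(\mathsf v,\mathsf w)$ and take the flux $(-\mathsf w,\mathsf P(\mathsf v))$. We assume $\mathsf P'<0<\mathsf P''$ near the profile, and extend $\mathsf P$ so that (A1) holds. Put $c_\pm=(-\mathsf P'(\mathsf v_\pm))^{1/2}$. Consider a shock of speed $-s$ with $c_-<s<c_+$ that satisfies (A3). This is the case for all sufficiently weak shocks \cite{FS}.

In the frame of the shock the incoming speeds are $s-c_-$, $s+c_-$ and $s-c_+$. The outgoing eigenvector is $(1,-c_+)^\top$. Hence
\[
\ell=\gamma^{-1}(c_+,1),\qquad\gamma=(c_++s)(\mathsf v_+-\mathsf v_-).
\]
In the equilibrium of Remark~\ref{r:eq} we have $S_\pm=\operatorname{diag}(c_\pm^{-2},1)$. The three numbers $\gamma^2\ell_kS_k\ell_k^\top$ are $(c_++c_-)^2/(2c_-^2)$, $(c_+-c_-)^2/(2c_-^2)$ and $2$. Formulas \eqref{D} and \eqref{drift} give
\[
D=\frac{s\,(c_+^2-c_-^2)}{c_-^2\gamma^2},\qquad
b=\frac{\|\rho\|_{L^2}^2}{2\gamma}\Big(\frac{\mathsf P''(\mathsf v_+)}{c_+^2}-\frac{\mathsf P''(\mathsf v_-)}{c_-^2}\Big).
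\]
\end{example}

\appendix
\section{Bounds for the linearized flow}\label{s:app}

We prove Lemma~\ref{l:kernel}. The starting point is that $e$ almost solves the adjoint equation. For $t\ge2$,
\[
r:=e_t-e_{yy}-e_yA=\sum_k\sgn(a_k)\,g_t(y+a_kt)\,\ell_k\big(a_k-A(y)\big).
\]
On the side to which the mode $k$ belongs, $\ell_k(a_k-A(y))=O(e^{-c|y|})$. On the other side the Gaussian is $O(e^{-c(|y|+t)})$. Therefore
\begin{equation}\label{res}
|r|+|r_t|\lesssim e^{-c(|y|+t)}.
\end{equation}

\emph{Identification of $l_k$.} Theorem~\ref{t:green} and the short-time Gaussian bounds show that $\int|G|\dd x\lesssim1$. Duhamel's formula and \eqref{res} then give, for $2\le s<t$,
\[
e(y,t)=\int e(x,s)G(x,t-s;y)\dd x+O(e^{-cs}).
\]
As $s\to\infty$ we have $\int e(x,s)\bar u'(x)\dd x\to\ell(u_+-u_-)=1$. Moreover $\|e(s)\|_{L^1}\lesssim s$ and $|G^*(x,t-s;y)|\lesssim(t-s)^{-1/2}$. Taking $s=t^{1/4}$, we find
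\[
\sup_{y\ne0}|e(y,t)-e^*(y,t-s)|\to0\qquad(t\to\infty).
\]
Evaluate this at $y=-at$, with $a\notin\{0,a_1,\dots,a_{n+1}\}$. We get $\sum_{a_k>a}(l_k-\ell_k)=0$ for $a>0$, and $\sum_{a_k<a}(l_k-\ell_k)=0$ for $a<0$. Hence $l_k=\ell_k$ for all $k$.

\emph{Proof of \eqref{env}.} It follows that $e-e^*$ and its $y$-derivative are $O(e^{-c(|y|+t)})$ for $t\ge1$ and $y\ne0$. Thus $G-\bar u'e$ obeys the bounds stated for $G^*$. On each half-line $\pm y>0$, every Gaussian in those bounds is centred at a point $y=\alpha x+\beta t$ with $\alpha\ne0$ and $\beta\ne0$. The term $e^{-c(|x-y|+t)}$ is at most $Ct^{-1/2}\Gamma$ for $t\ge1$, once the constant $c$ in $\Gamma$ is small. For $t\le1$ we have $e=0$, and the short-time bounds for $G$ and $G_y$ apply. The last row of $K$ is explicit, and is bounded by terms with $\alpha=0$ and $\beta=-a_k$. This proves \eqref{env}, and with it the first bound in \eqref{op}.

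\emph{The time derivative.} For the last row, \eqref{ey} gives $\|e_{tty}(t)\|_{L^1}\lesssim t^{-1}$. For the other rows, parabolic regularity covers $1\le t\le4$, so let $t\ge4$ and $h=t/2$. Write $E(t)\varphi=\int e(y,t)\varphi(y)\dd y$, and regard $r(t)$ as a functional in the same way. Then $E'=E\cL+r$. Put
\[
B(t)=e^{t\cL}\partial_x,\qquad\widetilde B(t)=B(t)-\bar u'E(t)\partial_x,\qquad J=\partial_x-A .
\]
The first $n$ rows of $\cK$ are $-\widetilde B$. On $L^\infty$ we have $\|\widetilde B(t)\|\lesssim t^{-1/2}$ and $\|B(t)\|\lesssim1+t^{-1/2}$. Since $\cL=\partial_xJ$, we have $B'(t)=B(h)JB(h)$, and therefore
\begin{equation}\label{Bprime}
\widetilde B'(t)=\widetilde B(h)JB(h)+\bar u'\big[E(h)\cL B(h)-E'(t)\partial_x\big].
\end{equation}
The profile equation gives $J\bar u'=0$. Consequently $JB(h)=Je^{\cL}\widetilde B(h-1)$. The operator $Je^{\cL}$ is bounded on $L^\infty$, so the first term in \eqref{Bprime} has norm $O(t^{-1})$.

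Finally, $\frac{\mathrm d}{\mathrm ds}[E'(s)B(t-s)]=r'(s)B(t-s)$. Integrating over $[h,t]$ shows that the bracket in \eqref{Bprime} equals
\[
-r(h)B(h)-\int_h^tr'(s)B(t-s)\dd s .
\]
By \eqref{res} its norm is $O(e^{-ct})$. This proves the second bound in \eqref{op}. \qed

\end{document}
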